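\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CP}{\C\PP}
\newcommand{\RP}{\R\PP}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\age}{\mathrm{age}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\diff}{\mathrm{d}}

\begin{document}

\title{On the classification of Besse contact spheres}
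\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a contact form on the standard contact 5-sphere whose Reeb orbits are all closed is strictly contactomorphic to an ellipsoid. In every dimension, the same holds for Sasakian forms, and the Reeb flow of a Zoll convex contact sphere is topologically conjugate to the Hopf flow. We also show that the strata of a Besse sphere of restricted contact type in $\R^{2n}$ are integral homology spheres.
\end{abstract}

\maketitle

\section{Introduction}

Let $\alpha$ be a contact form on a closed connected manifold $Y$ of dimension $2n-1\geq3$, with contact distribution $\xi=\ker\alpha$ and Reeb flow $\psi^t$. The pair $(Y,\alpha)$ is \textbf{Besse} if $\psi^t$ has only closed orbits, and \textbf{Zoll} if moreover their minimal periods agree. A Besse flow is periodic \cite{Wad}, and we always rescale $\alpha$ so that its minimal period is $1$. We then have an effective action of $S^1=\R/\Z$, whose \textbf{strata} are the contact submanifolds
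\[
Y_k:=\fix(\psi^{1/k}),\qquad k\geq1.
\]
The basic examples are the ellipsoids
\[
E_{w_1,\ldots,w_n}=\Big\{z\in\C^n\ \Big|\ \pi\sum_j w_j|z_j|^2=1\Big\}
\]
with positive integer weights $w_j$, equipped with $\lambda_0=\frac12\sum_j(x_j\diff y_j-y_j\diff x_j)$. Their Reeb flow multiplies $z_j$ by $e^{2\pi iw_jt}$.

Mazzucchelli and Radeschi \cite{MR} proved that the non-empty strata of a Besse convex contact sphere are integral homology spheres, and asked whether this persists for spheres of restricted contact type in $\R^{2n}$. Gutt, Ramos and Tanny \cite{GRT} showed that the strata are $\F_2$ homology spheres in the star-shaped case. Behind these results stands the following problem, recorded as open in \cite{GRT}: \emph{is every Besse form on the standard contact sphere strictly contactomorphic to an ellipsoid?} (A strict contactomorphism is a diffeomorphism matching the contact forms.) The answer is yes in dimension $3$ \cite[Theorem~1.1]{MR}, and for Zoll forms in dimension $5$ \cite{Cha}.

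Our first result solves the problem in dimension $5$, for a larger class of contact manifolds. We call $(Y,\alpha)$ \textbf{admissible} if it is the boundary of a Liouville domain $W$ that has the integral homology of a point and whose symplectic homology $\SH_*(W;\F_p)$ vanishes for all primes $p$. Such a $Y$ is an integral homology sphere. Every contact form on the standard contact sphere is admissible. So is every integral homology sphere of restricted contact type in $\R^{2n}$, by Alexander duality and Viterbo's transfer from a large ball \cite{Vit}.

\begin{maintheorem}\label{t:five}
Every admissible Besse contact $5$-manifold is strictly contactomorphic to an ellipsoid. In particular, this holds for every Besse convex contact sphere in $\R^6$.
\end{maintheorem}

In higher dimension we solve the problem when $\alpha$ is \textbf{Sasakian}, that is, when $\xi$ carries a $\psi^t$-invariant integrable CR structure compatible with $\diff\alpha$.

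\begin{maintheorem}\label{t:sasaki}
An admissible Besse contact manifold is strictly contactomorphic to an ellipsoid if and only if it is Sasakian. In this case its complex cone is $\C^n$ with a linear $\C^*$-action.
\end{maintheorem}

In particular, a normal isolated singularity with a good $\C^*$-action is a smooth point if its link is the standard contact sphere. For threefolds this is due to McLean \cite{McL}, who needs no action. The Zoll case of Theorem~\ref{t:sasaki} is covered by the argument of Li and Zhou \cite{LZ1}, which ends with the Kobayashi--Ochiai theorem. The lack of a weighted version of that theorem is discussed in \cite{GS}, and related conjectures are stated in \cite{LZ2,GS}.

Without integrability, we can identify Zoll convex Reeb flows topologically. As in \cite{MR}, a convex contact sphere is a level set $H^{-1}(1)\subset\R^{2n}$ of a positively $2$-homogeneous convex function; we assume $H$ to be smooth with positive definite Hessian away from the origin.

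\begin{maintheorem}\label{t:zoll}
Let $Y\subset\R^{2n}$ be a Zoll convex contact sphere. Then its Reeb flow is topologically conjugate to the Hopf flow on $S^{2n-1}$. The symplectic manifold $Y/S^1$ is homeomorphic to $\CP^{n-1}$ and has the same Chern classes.
\end{maintheorem}

The quotient is clearly homotopy equivalent to $\CP^{n-1}$, but for $n\geq4$ this homotopy type contains infinitely many homeomorphism types. For the symplectic homotopy projective spaces recognized by Zhou, the homeomorphism type is left as a question in \cite{Zho}.

The proofs of Theorems~\ref{t:five} and~\ref{t:sasaki} start from a description of the strata, whose first point answers the question of \cite{MR} quoted above. We write $\vol(Z)=\int_Z\alpha\wedge(\diff\alpha)^{d-1}$ for a contact submanifold $Z$ of dimension $2d-1$.

\begin{maintheorem}\label{t:strata}
Let $Y$ be an admissible Besse contact manifold.
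\begin{itemize}
\item[(i)] Every non-empty stratum $Y_k$ is an integral homology sphere.
\item[(ii)] Write $\dim Y_k=2d_k-1$, with $d_k=0$ if $Y_k=\varnothing$, and let $(m_w)_{w\geq1}$ be the unique finitely supported sequence of integers with $d_k=\sum_{k|w}m_w$ for all $k$. Then $\vol(Y_k)=\prod_{k|w}w^{-m_w}$ whenever $Y_k\neq\varnothing$.
\item[(iii)] Every $3$-dimensional stratum is strictly contactomorphic to an ellipsoid.
\end{itemize}
\end{maintheorem}

Point (i) follows the method of \cite{CGG,GRT}; what we add is the passage to integer coefficients and to admissible manifolds. For an ellipsoid, $m_w$ is the number of weights equal to $w$. The link between Theorem~\ref{t:strata} and the classification is that, in general, the $m_w$ determine the Floquet multipliers of all orbits up to complex conjugate pairs (Proposition~\ref{p:weights}). We remove this ambiguity with Seiberg--Witten theory in dimension $5$, and with Kodaira vanishing in the Sasakian case.

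We do not solve the general problem in dimension $7$ and higher. There we do not even know that $m_w\geq0$, which would say that the periods of $Y$, with their multiplicities, are those of an ellipsoid.

\subsection{Organization of the paper}
Section~\ref{s:strata} contains the proof of Theorem~\ref{t:strata} and the study of the Floquet multipliers. Theorems~\ref{t:five}, \ref{t:sasaki} and~\ref{t:zoll} are proved in Sections~\ref{s:five}, \ref{s:sasaki} and~\ref{s:zoll} respectively. Appendix~\ref{a:arith} collects two arithmetic lemmas.

\section{The strata and their weights}\label{s:strata}

In Sections~\ref{s:strata}--\ref{s:sasaki}, $Y=\partial W$ is an admissible Besse contact manifold.

\subsection{The setting}
Over any $S^1$-space, $\C_w$ denotes the trivial line bundle on whose fibers $t$ acts by $e^{2\pi iwt}$, and $u\in H^2_{S^1}$ is the Chern class of $\C_1$. If $Z$ is an integral homology $(2d-1)$-sphere with a locally free action, the Gysin sequence gives
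\begin{equation}\label{e:ring}
H^*_{S^1}(Z;\Z)=\Z[u]/(\nu u^d)
\end{equation}
for some integer $\nu=\nu(Z)\geq1$. Equivariant line bundles are classified by $H^2_{S^1}$, so for $d\geq2$ each of them is isomorphic to a unique $\C_w$. We fix an invariant compatible complex structure on $\xi$, and define $c\in\Z$ by $\det\xi\cong\C_c$.

We will use Moser's argument in the following form: if the contact forms of a path $\alpha_s$ have the same Reeb vector field, the vector field $V_s\in\ker\alpha_s$ defined by $\diff\alpha_s(V_s,\cdot)=-\dot\alpha_s$ integrates to strict contactomorphisms between them.

Let $\sigma$ be the discrete set of $t>0$ such that $Y(t):=\fix(\psi^t)\neq\varnothing$. Let $\Sigma\subset Y(t)$ be a connected component, of dimension $2d-1$. Along $\Sigma$, the map $\diff\psi^t|_\xi$ has constant eigenvalues $e^{2\pi i\theta_j}$, with $\theta_j\in[0,1)$, and exactly $d-1$ of the $\theta_j$ vanish. We set $\age(\Sigma,t)=\sum_j\theta_j$. In a unitary trivialization compatible with that of $\det\xi$, the linearized flow along a $t$-periodic orbit in $\Sigma$ is homotopic with fixed ends to a diagonal rotation by angles $2\pi r_j$, where $r_j\equiv\theta_j$ mod $1$ and $\sum_j r_j=ct$. Its lower Conley--Zehnder index $\sum_j(2\lceil r_j\rceil-1)$ is therefore
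\[
\mu(\Sigma,t)=2\big(ct-\age(\Sigma,t)\big)+n+1-2d\equiv n+1\mod 2.
\]
We also set
\[
\mu^+(\Sigma,t):=\mu(\Sigma,t)+\dim\Sigma=2\big(ct-\age(\Sigma,t)\big)+n.
\]
For integers $j\geq1$ (with $t<j$ in the second formula), we obtain
\begin{equation}\label{e:sym}
\mu(\Sigma,j+t)=2cj+\mu(\Sigma,t),\qquad \mu^+(\Sigma,j-t)=2cj+1-\mu(\Sigma,t).
\end{equation}

\subsection{Symplectic homology}
Let $\SH^t_*$ and $\SH_*^{(a,b)}$ be the filtered symplectic homology groups of $W$ over $\F_p$, and let $\epsilon>0$ be small. Besides the long exact sequences of the action filtration, we need three known facts.
\begin{itemize}
\item[(a)] $\SH^\epsilon_*\cong H_{*+n}(W,Y;\F_p)$ is one-dimensional, in degree $n$. Since $\SH_*(W)=0$, the group $\SH^{(\epsilon,\infty)}_*$ is one-dimensional, in degree $n+1$.
\item[(b)] For $t\in\sigma$, we have $\SH_*^{(t-\epsilon,t+\epsilon)}\cong\bigoplus_\Sigma H_{*-\mu(\Sigma,t)}(\Sigma;o_\Sigma\otimes\F_p)$, where $\Sigma$ ranges over the components of $Y(t)$ and $o_\Sigma$ is a local system with fiber $\Z$ \cite[Appendix~B]{KvK}.
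\item[(c)] The Smith inequality: $\dim\SH^{t}_*\leq\dim\SH_*^{pt}$ if $pt\notin\sigma$ \cite{Sei,SZ}; see \cite[Theorem~2.5]{CGG}.
\end{itemize}
The lower index bound in the next proof is the dynamical convexity argument of \cite{GRT}, and the use of (c) comes from \cite{CGG}.

\begin{prop}\label{p:floer}
For each $t\in\sigma$, the manifold $Y(t)$ is an integral homology sphere. If $2d(t)-1$ is its dimension and $\age(t)$ its age, then
\begin{equation}\label{e:count}
ct-\age(t)=\sum_{s\in\sigma,\ s\leq t}d(s).
\end{equation}
Moreover $c>0$.
\end{prop}

\begin{proof}
If $c\leq0$, then $\mu^+\leq n$ for all $(\Sigma,t)$, and (b) contradicts (a). So $c>0$, and $\mu$ attains its minimum $\mu_0$ at finitely many periods. Let $t_0$ be the largest of them, and take $p=2$. The group $\SH^{(\epsilon,t_0-\epsilon)}_{\mu_0-1}$ vanishes, so $\SH_{\mu_0}^{(\epsilon,t_0+\epsilon)}\neq0$. By the parity of $\mu$, the group $\SH_*^{(t_0+\epsilon,\infty)}$ vanishes in degrees $\leq\mu_0+1$. Hence $\SH_{\mu_0}^{(\epsilon,\infty)}\neq0$, and $\mu_0=n+1$.

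Let now $p$ be any prime, and $j\geq1$ an integer. By~\eqref{e:sym}, the group $\SH_*^{j+\epsilon}\cong\SH_{*+1}^{(j+\epsilon,\infty)}$ is supported in degrees $\geq 2cj+n$. Again by~\eqref{e:sym}, the periods $t<j$ only contribute to it in degrees $\leq 2cj-n$. The constants contribute in degree $n$. The period $j$ contributes in degrees $\leq2cj+n$, with rank at most one in the top degree. Thus $\dim\SH_*^{j+\epsilon}\leq1$. Every component of $(0,\infty)\setminus\sigma$ contains a number $(j+\epsilon)/p^r$, so (c) gives $\dim\SH_*^t\leq1$ for all $t\notin\sigma$. The groups in (b) have zero Euler characteristic. Therefore $\SH_*^t$ is one-dimensional, in a degree $e(t)\equiv n$ mod $2$, and the groups in (b) have dimension at most $2$.

For $p=2$, this shows that $Y(t)$ is an $\F_2$ homology sphere. Unless it is a circle, we have $H^1(Y(t);\F_2)=0$, so the local system is trivial. The total $\F_p$ Betti number of the closed orientable manifold $Y(t)$ is then $2$ for all $p$, and $Y(t)$ is an integral homology sphere.

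Finally, for $p=2$, the two classes in (b) lie in degrees $\mu$ and $\mu^+$, and also in degrees $e(t-\epsilon)+1$ and $e(t+\epsilon)$. By parity, $e(t+\epsilon)=\mu^+=e(t-\epsilon)+2d(t)$. Since $e(\epsilon)=n$, we get~\eqref{e:count}.
\end{proof}

This proves Theorem~\ref{t:strata}(i). By the definition of the $m_w$, the number $d(t)$ is the sum of the $m_w$ with $wt\in\Z$. So the right-hand side of~\eqref{e:count} is $\sum_w m_w\lfloor wt\rfloor$. Writing $\{\cdot\}$ for the fractional part, we obtain
\begin{equation}\label{e:virtual}
n=\sum_w m_w,\qquad c=\sum_w m_ww,\qquad \age(t)=\sum_w m_w\{wt\}\quad\forall t\in\sigma.
\end{equation}

\subsection{The volume}

\begin{proof}[Proof of Theorem~\ref{t:strata}(ii)]
Let $(Z,\beta)$ be a contact integral homology $(2d-1)$-sphere with $1$-periodic Reeb flow. The map $H^{2d-1}(Z)\to H^{2d-2}_{S^1}(Z)$ of the Gysin sequence sends a generator to $\pm\nu u^{d-1}$. Over $\R$ it is the integration along the orbits, and sends $\beta\wedge(\diff\beta)^{d-1}$ to $\pm u^{d-1}$. Hence
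\begin{equation}\label{e:nu}
\nu(Z,\beta)=1/\vol(Z,\beta).
\end{equation}
Let $p$ be a prime, $v_p$ the $p$-adic valuation, and $Z'\subset Z$ the fixed set of $\Z_p\subset S^1$. The stabilizers in $Z\setminus Z'$ have order prime to $p$, so $H^*_{S^1}(Z,Z';\Z_{(p)})$ vanishes in large degrees. If $Z'$ is empty, \eqref{e:ring} gives $v_p(\nu(Z,\beta))=0$. If $Z'$ is an integral homology $(2d'-1)$-sphere, then $p\beta$ still has $1$-periodic Reeb flow on $Z'$, and \eqref{e:ring} and~\eqref{e:nu} give
\[
v_p(\nu(Z,\beta))=v_p(\nu(Z',\beta))=d'+v_p(\nu(Z',p\beta)).
\]
Starting from $(Y_k,\alpha)$ and iterating, we find
\[
v_p(\nu(Y_k))=\sum_{r\geq1}d_{\mathrm{lcm}(k,p^r)}=\sum_{k|w}m_wv_p(w).\qedhere
\]
\end{proof}

\subsection{Isotropy representations}
Let $y\in Y$ have stabilizer of order $k$. Its \textbf{weights} are the residues $x_1,\ldots,x_{n-1}\in\Z/k$ such that $\diff\psi^{1/k}|_{\xi_y}$ has eigenvalues $e^{2\pi ix_j/k}$. We set $x_n=0$, and compare the weights with the $m_w$ by means of
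\[
f_y:\Z/k\to\Z,\qquad f_y(x)=\#\{j\ |\ x_j=x\}-\sum_{w\equiv x}m_w.
\]

\begin{prop}\label{p:weights}
We have $f_y(x)=f_y(-x)$ for all $x$. If moreover
\begin{equation}\label{e:modulus}
\prod_{x:\ \zeta^x\neq1}|1-\zeta^x|^{f_y(x)}=1\qquad\text{whenever }\zeta^k=1,
\end{equation}
then $f_y=0$.
\end{prop}

\begin{proof}
Fix $j\geq1$, and set $t=j/k$ and $\zeta=e^{2\pi it}$. The formula for $d(t)$ and~\eqref{e:virtual} read
\[
\sum_{\zeta^x=1}f_y(x)=0,\qquad\sum_xf_y(x)=0,\qquad\sum_xf_y(x)\{tx\}=0.
\]
Let $g(l)=\sum_xf_y(x)e^{2\pi ilx/k}$. By the first identity,
\[
\sum_{l\geq1}\frac{g(lj)}{l}=-\sum_{\zeta^x\neq1}f_y(x)\log(1-\zeta^x).
\]
Since $\operatorname{Im}\log(1-\zeta^x)=\pi(\{tx\}-\frac12)$, the three identities show that this sum is real. Under~\eqref{e:modulus} it vanishes. Lemma~\ref{l:dirichlet} gives $\operatorname{Im}g=0$ in general, and $g=0$ under~\eqref{e:modulus}. Fourier inversion completes the proof.
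\end{proof}

\subsection{Isolated exceptional orbits}\label{s:isolated}
Consider a stratum $Y_k$ of dimension $2d-1$, where $k$ is the order of its generic stabilizer. Assume that either $d=2$, or $d=n=3$ and $Y$ has no $3$-dimensional stratum. Every smaller non-empty stratum is then a single orbit. So $Y_k$ has finitely many exceptional orbits, with stabilizers of orders $kp_1,\ldots,kp_r$, where $p_1>\ldots>p_r\geq2$ are pairwise coprime. Hence $m_{kp_i}=1$, $m_k=d-r$, and $m_w=0$ for the other multiples $w$ of $k$.

Let $T_i$ be the multiset of the $d-1$ weights tangent to $Y_k$ at the $i$-th exceptional orbit, divided by $k$. They are units of $\Z/p_i$. Let $S_i$ be the multiset formed by the residues mod $p_i$ of the $p_j$ with $j\neq i$, together with $d-r$ copies of $1$ if $r\leq d$, or $r-d$ copies of $-1$ if $r>d$. The \textbf{reduction} of a multiset is what remains after deleting pairs $\{x,-x\}$ as long as possible. Proposition~\ref{p:weights}, restricted to the multiples of $k$, gives:
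\begin{equation}\label{e:reduction}
\text{if $p_i>2$, then $S_i$ and $T_i$ have the same reduction.}
\end{equation}
When $d=3$, so that $k=1$, we also have
\begin{equation}\label{e:product}
\prod_{x\in T_i}x\equiv\prod_{j\neq i}p_j\mod p_i.
\end{equation}
Indeed, choose integers $a,b$ with $T_i=\{a,b\}$ mod $p_i$ for all $i$. The orbibundle $(\C_a\oplus\C_b)/S^1$ over $Y/S^1$ has a section that is the identity of $\C^2$ in a linear chart at each singular point, and is transverse to zero elsewhere. So its Euler number $ab\,\vol(Y)=ab/(p_1\cdots p_r)$ is congruent to $\sum_i1/p_i$ mod $1$, which gives~\eqref{e:product}. Lemma~\ref{l:coprime} now implies
\begin{equation}\label{e:few}
r\leq d.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:strata}(iii)]
By~\eqref{e:few}, a $3$-dimensional stratum is a Seifert fibered homology sphere with at most two exceptional fibers. It is thus diffeomorphic to $S^3$, and every Besse form on $S^3$ is strictly contactomorphic to an ellipsoid \cite[Theorem~1.1]{MR}.
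\end{proof}

\section{Besse contact 5-spheres}\label{s:five}

In this section $n=3$. We first show that one invariant contact $3$-sphere is enough to recognize an ellipsoid, and then we produce such a sphere.

\subsection{Invariant 3-spheres}
We need an equivariant version of Gromov's recognition of $\C^2$. The proof is Gromov's \cite{Gro}, carried out equivariantly.

\begin{lem}\label{l:gromov}
Let a finite group $G$ act on $\C^2$ by diagonal unitary matrices. Let $V$ be a connected exact symplectic $4$-manifold with a symplectic $G$-action, which agrees with $\C^2$ outside a compact set. Then there is an equivariant symplectomorphism $V\to\C^2$ equal to the identity outside a compact set.
\end{lem}

\begin{proof}
Without $G$ this is \cite[Theorem~9.4.2]{MS}, so we may take $V=\C^2$, with an action that is linear outside a compact set. Compactify a large bidisc to $(S^2\times S^2,\omega_0)$, with factors of equal area. The action extends, and is a product of rotations on $(S^2\times U)\cup(U\times S^2)$ for a small round disc $U$ about $\infty$. Choose an invariant compatible almost complex structure $J$ that is standard on this set. The $J$-spheres in the classes of the two factors form two smooth foliations, which we call horizontal and vertical, and each leaf of one meets each leaf of the other once and transversely \cite[Section~9.4]{MS}.

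For $z\in U$, the spheres $S^2\times\{z\}$ and $\{z\}\times S^2$ are leaves. So the vertical leaf through $(z,\infty)$ meets $S^2\times U$ in the graph of a holomorphic map $F_z:U\to S^2$. This map is constant if $z\in U$, and avoids $U$ otherwise. Let $\zeta$ be the standard coordinate on $U$ centered at $\infty$. Replace $F_z(\zeta)$ by $F_z(\beta(|\zeta|)\zeta)$, where $\beta$ is non-decreasing, vanishes near $0$, and equals $1$ near $\partial U$. The new leaves are symplectic, since $\zeta\mapsto\beta(|\zeta|)\zeta$ has non-negative Jacobian. They form an invariant foliation transverse to the horizontal one. Modify the horizontal foliation in the same way; the two modifications take place in disjoint regions.

Let $\Phi$ send the intersection of the vertical leaf through $(z_1,\infty)$ and the horizontal leaf through $(\infty,z_2)$ to $(z_1,z_2)$. This is an equivariant diffeomorphism, equal to the identity near the two spheres at infinity. The form $\omega_1=\Phi_*\omega_0$ is positive on both factors, so $\omega_0\wedge\omega_1>0$, and all convex combinations of $\omega_0$ and $\omega_1$ are symplectic. On the bidisc, $\omega_1-\omega_0$ has an invariant compactly supported primitive, and Moser's argument concludes.
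\end{proof}

\begin{prop}\label{p:recognition}
If $Y$ contains an invariant contact submanifold $B$ diffeomorphic to $S^3$, then $Y$ is strictly contactomorphic to an ellipsoid.
\end{prop}

\begin{proof}
By \cite[Theorem~1.1]{MR}, we can identify $(B,\alpha)$ with some $E_{w_1,w_2}$. The cooriented submanifold $B$ is the transverse zero set of an invariant section of an equivariant line bundle, which must be some $\C_w$. So $B=f^{-1}(0)$, where $f:Y\to\C$ satisfies $f\circ\psi^t=e^{2\pi iwt}f$, and the symplectic normal bundle of $B$ is $\C_w$. By Stokes' theorem,
\[
w\,\vol(Y)=\frac1{2\pi}\int_{Y\setminus B}\diff(\arg f)\wedge(\diff\alpha)^2=\vol(B),
\]
so $w>0$. Let $E=E_{w_1,w_2,w}$. There is an equivariant diffeomorphism between neighborhoods of $B\subset Y$ and $\{z_3=0\}\subset E$ that matches the contact forms and their differentials at the points of $B$. Moser's argument makes it a strict contactomorphism. On a punctured neighborhood of $B$, the invariant function $f/z_3$ has zero winding number, and hence a logarithm. After a cutoff, we can therefore assume $f=z_3$ near $B$.

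The hypersurface $V=f^{-1}(0,\infty)$ is transverse to the Reeb flow and invariant under $G=\Z_w$. The map $(t,v)\mapsto\psi^t(v)$ identifies
\[
(Y\setminus B,\alpha)=\big((S^1\times V)/G,\ \diff t+\lambda\big),\qquad\lambda:=\alpha|_V.
\]
For $E$, the same construction gives $V_0=\{Q<1\}\subset\C^2$, where $Q=\pi(w_1|z_1|^2+w_2|z_2|^2)$, with the form $\lambda_0$ and a diagonal $G$-action. Outside a compact set, $(V,\lambda)$ agrees with $(\{1-\delta<Q<1\},\lambda_0)$ for some $\delta>0$. It is connected, since an exact symplectic manifold has no closed component. Lemma~\ref{l:gromov} provides an equivariant symplectomorphism $\Phi:V\cup\{Q\geq1\}\to\C^2$. After conjugating it by the two Liouville flows for a large time, $\Phi$ is the identity on $\{Q>1-\delta\}$, and so $\Phi(V)=V_0$. We have $\Phi^*\lambda_0-\lambda=\diff g$ for a function $g$ vanishing on the end of $V$, which is then $G$-invariant. The map $(t,v)\mapsto(t-g(v),\Phi(v))$ induces a strict contactomorphism $Y\setminus B\to E\setminus\{z_3=0\}$. It is the identity near $B$, and so it extends to $Y$.
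\end{proof}

\subsection{Resolution of the quotient}\label{s:resolution}
Assume that $Y$ has no $3$-dimensional stratum. By~\eqref{e:few}, it has $r\leq3$ exceptional orbits. Setting $p_i=1$ for $r<i\leq3$, we have
\[
p_1\geq p_2\geq p_3,\qquad c=p_1+p_2+p_3,\qquad 1/\vol(Y)=\nu=p_1p_2p_3.
\]
We will compare the symplectic orbifold $X=Y/S^1$ with the weighted projective plane $X_0=E_{p_1,p_2,p_3}/S^1$.

Choose a compatible almost complex structure on $X$ that is standard in equivariant Darboux charts at the singular points. Let $\rho:\tilde X\to X$ be the minimal resolution, and $J$ its almost complex structure. The exceptional set consists of Hirzebruch--Jung chains of spheres, with neighborhoods $U_1,\ldots,U_r$. As usual, $J$ is compatible with a symplectic form: make the K\"ahler potential constant very near the singular points, pull back, and add a small multiple of a closed $(1,1)$-form that is supported in the $U_i$ and positive near the chains.

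The exceptional orbits have codimension $4$, so the regular part of $X$ has $H^1=0$ and $H^2=\Z u$. By the Mayer--Vietoris sequence, $b_1(\tilde X)=0$ and
\begin{equation}\label{e:lattice}
H^2(\tilde X;\Z)=\Big\{mu+\sum_i\lambda_i\ \Big|\ m\in\Z,\ \lambda_i\in H^2(U_i;\Z),\ \lambda_i|_{\partial U_i}=mu|_{\partial U_i}\Big\}.
\end{equation}
We call $m$ the \textbf{degree}. Over $\Q$ the sum is orthogonal, $u^2=1/\nu$, and each $H^2(U_i)$ is negative definite. So $b^+(\tilde X)=1$. The canonical class is $K=-cu+\sum_iK_i$, where $K_i$ is the canonical class of $U_i$. By minimality, $K_i$ is a rational combination of exceptional curves with non-positive coefficients. We set
\[
\chi(A)=1+\tfrac12(A^2-K\cdot A),
\]
and call a class \textbf{effective} if it is dual to a possibly empty sum of $J$-curves. We need two facts.
\begin{itemize}
\item[(I)] If $\chi(A)\geq1$, then $A$ or $K-A$ is effective. Indeed, since $b^+=1$ and $b_1=0$, the wall-crossing formula \cite{LL} shows that one of the two has non-zero Seiberg--Witten invariant in the chamber of the symplectic form, and Taubes' theorem \cite{Tau} applies.
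\item[(II)] A non-exceptional irreducible $J$-curve $C$ has positive degree and $\chi(C)\geq1$. Indeed, $u\cdot C>0$ is the area of $\rho(C)$, and positivity of intersections gives $K\cdot C<0$. The adjunction inequality $C^2+K\cdot C\geq-2$ gives $\chi(C)\geq-K\cdot C$.
\end{itemize}
All of this applies as well to the minimal resolution $\tilde X_0$ of $X_0$, with its complex structure.

\begin{lem}\label{l:same}
For each $i\leq r$ we have $T_i=S_i$. That is, $X$ and $X_0$ have the same weights.
\end{lem}

\begin{proof}
By~\eqref{e:reduction}, either $T_i=S_i$, or $T_i=\{x,-x\}$ and $S_i=\{x_0,-x_0\}$. In both cases, the $i$-th singularities of $X$ and $X_0$ are isomorphic. Let $h(m)$ be the maximum of $\chi$ over the classes of degree $m$. By~\eqref{e:lattice},
\[
h(m)=1+\frac{m(m+c)}{2\nu}+\sum_i\varepsilon_i(m),
\]
where $\varepsilon_i(m)$ is the maximum of $\frac12(\lambda_i^2-K_i\cdot\lambda_i)$ subject to $\lambda_i|_{\partial U_i}=mu|_{\partial U_i}$. Since $u$ generates $H^2(\partial U_i;\Z)\cong\Z/p_i$, the function $\varepsilon_i$ is $p_i$-periodic, and its mean only depends on the singularity. If $h_0$ is the analogous function for $X_0$, then $h-h_0=\sum_ie_i$, where $e_i$ is $p_i$-periodic with mean zero.

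Suppose that $-c<m<0$. If $A$ has degree $m$, then $A$ and $K-A$ both have negative degree, so $h(m)\leq0$ by (I) and (II). On the other hand, $h_0(m)\geq0$. Indeed, the line bundle $A=\rho^*\OO(m)/\text{torsion}$ on $\tilde X_0$ satisfies $\rho_*A=\OO(m)$ and $R^1\rho_*A=0$ \cite{Esn}, so that $\chi(A)=\chi(X_0,\OO(m))=0$.

Thus $h-h_0\leq0$ at $c-1$ consecutive integers. If $\tau$ denotes the shift, $h-h_0$ is annihilated by $\prod_i(1+\tau+\ldots+\tau^{p_i-1})$, a polynomial of degree $c-3$ with positive coefficients. So $h-h_0$ vanishes at $c-2$ consecutive integers, and hence everywhere. Since the periods are pairwise coprime, every $e_i$ vanishes.

If $T_i=\{x,-x\}$, the singularity is of type $A_{p_i-1}$. Then $K_i=0$, and $H^2(U_i;\Z)$ is the negative of the weight lattice. Its shortest vectors give
\[
\varepsilon_i(jx)=-\frac{j(p_i-j)}{2p_i},\qquad 0\leq j<p_i.
\]
Among the non-zero residues, $\varepsilon_i$ is maximal exactly at $\pm x$. So $e_i=0$ implies $x=\pm x_0$.
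\end{proof}

\subsection{Proof of Theorem~\ref{t:five}}
If $Y$ has a $3$-dimensional stratum, the statement follows from Theorem~\ref{t:strata}(iii) and Proposition~\ref{p:recognition}. Otherwise, we are in the setting of Section~\ref{s:resolution}. By Lemma~\ref{l:same} and~\eqref{e:lattice}, we can identify the lattices of $\tilde X$ and $\tilde X_0$ in a way that preserves $u$, $K$, and the classes of the exceptional curves.

Let $A$ be the class of the strict transform of $\{z_3=0\}\subset X_0$. This is a smooth rational curve of degree $p_3$. It meets the chain of $U_i$, for $i\leq\min\{r,2\}$, once and transversely in an end component, and misses all the other exceptional curves. By (II) in $\tilde X_0$, we have $\chi(A)\geq1$. Since $K-A$ has negative degree, (I) shows that $A$ is effective in $\tilde X$.

Let $C$ be a non-exceptional component of a $J$-holomorphic representative of $A$. By (II) in $\tilde X$ and (I) in $\tilde X_0$, its class is effective in $\tilde X_0$. So its degree is that of a non-constant weighted homogeneous polynomial, and is at least $p_3$. It follows that $C$ has degree $p_3$, and $A=[C]+Z$ for a non-negative combination $Z$ of exceptional curves. A non-zero polynomial of degree $p_3$ is a multiple of $z_3$, unless $p_2=p_3=1$, in which case it is a linear form in the variables of weight one. In both cases, the strict transform of its zero set has class $A$. So we also have $[C]=A+Z'$ for a non-negative combination $Z'$ of exceptional curves. Therefore $Z=Z'=0$.

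By the adjunction formula, $C$ is an embedded sphere, and it meets the chains as described above. Write a singularity met by $\rho(C)$ as the quotient of $\C^2$ by $(z_1,z_2)\mapsto(\zeta z_1,\zeta^qz_2)$, with $\zeta^p=1$ and $0<q<p$. Up to exchanging the coordinates, the resolution has coordinates $(z_1^p,z_2/z_1^q)$ near the intersection point, and the end component is given by the vanishing of the first one. By transversality, $\rho(C)$ lifts to the smooth invariant disc $z_2=z_1^q\varphi(z_1^p)$, with $\varphi$ holomorphic.

Hence the preimage $B\subset Y$ of $\rho(C)$ is an invariant contact submanifold. It is Seifert fibered over a sphere, with at most two exceptional fibers, of orders $p_1$ and $p_2$, and with Euler number of modulus $u\cdot A=1/(p_1p_2)$. So $B$ is a lens space whose first homology has order $p_1p_2\,(u\cdot A)=1$, that is, $B\cong S^3$. Proposition~\ref{p:recognition} completes the proof.\qed

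\section{The Sasakian case}\label{s:sasaki}

Ellipsoids are Sasakian. Conversely, assume that $Y$ is Sasakian. We recall from \cite{BG} that $X=Y/S^1$ is then a K\"ahler orbifold, and $L=\C_1/S^1$ is a positive holomorphic line bundle on it. The complex cone of $Y$ is the normal affine variety
\[
\CC=\operatorname{Spec}\RR,\qquad\RR=\bigoplus_{m\geq0}\RR_m,\qquad\RR_m=H^0(X,L^m).
\]
It has a $\C^*$-action with vertex $0$, and $\CC\setminus\{0\}\cong Y\times(0,\infty)$. Since $\det\xi\cong\C_c$ with $c>0$, the orbifold $X$ is Fano and $K_X\cong L^{-c}$. Let $\kappa$ be the largest order of a stabilizer, so that $\min\sigma=1/\kappa$.

\subsection{The Hilbert series}
The first step adapts the Hilbert polynomial argument of Kobayashi and Ochiai \cite{KO}.

\begin{lem}\label{l:hilbert}
There are integers $1\leq w_1\leq\ldots\leq w_n=\kappa$ such that
\[
\sum_m\dim(\RR_m)\,q^m=\prod_{i=1}^n\frac1{1-q^{w_i}},
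\]
and the weights at the points of $Y_\kappa$ are $w_1,\ldots,w_{n-1}$ mod $\kappa$.
\end{lem}

\begin{proof}
By the orbifold Kodaira vanishing theorem, $\chi_m:=\chi(X,L^m)$ equals $\dim\RR_m$ for $m\geq0$, and vanishes for $-c<m<0$. Kawasaki's Riemann--Roch theorem \cite{Kaw} gives
\[
\chi_m=\sum_{t\in\sigma\cap(0,1]}e^{-2\pi imt}P_t(m),\qquad\forall m\in\Z.
\]
Here $P_t$ is a polynomial of degree $d(t)-1$, whose leading coefficient has modulus
\begin{equation}\label{e:kawasaki}
\frac{\vol(Y(t))}{(d(t)-1)!\,\prod_\lambda|1-\lambda|},
\end{equation}
and $\lambda$ ranges over the eigenvalues different from $1$ of $\diff\psi^t|_\xi$ along $Y(t)$. Consider the polynomial
\[
\Delta(q)=\sum_j\Delta_jq^j=\prod_{t\in\sigma\cap(0,1]}(1-e^{-2\pi it}q)^{d(t)}=\prod_w(1-q^w)^{m_w}.
\]
It has degree $c$ by~\eqref{e:virtual}, and $\sum_{j=0}^c\Delta_j\chi_{m-j}=0$ for all $m$. For $m\geq1$, the terms with $j>m$ vanish. Since $\chi_0=1$, we obtain $\sum_{m\geq0}\chi_mq^m=1/\Delta(q)$.

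Compare the leading terms of the two sides at the pole $\zeta=e^{2\pi it}$. By~\eqref{e:kawasaki},
\[
\frac{\vol(Y(t))}{\prod_\lambda|1-\lambda|}=\prod_{\zeta^w=1}w^{-m_w}\prod_{\zeta^w\neq1}|1-\zeta^w|^{-m_w}.
\]
By Theorem~\ref{t:strata}(ii), this is~\eqref{e:modulus}. So Proposition~\ref{p:weights} gives $f_y=0$ for all $y$. Take $y\in Y_\kappa$. Since $m_w=0$ for $w>\kappa$, each $m_w$ with $w\leq\kappa$ is the number of $x_j$ congruent to $w$ mod $\kappa$. The lemma follows.
\end{proof}

\subsection{Lines in the cone}
A graded ring with this Hilbert series need not be a polynomial ring. To go further, we use the orbifold version of Mori's bend-and-break.

\begin{thm}[Li--Zhou {\cite[Section~2]{LZ2}}]\label{t:LZ}
Let $X$ be a Fano orbifold of complex dimension $n-1$. For some $\ell\geq1$, there is a non-constant representable morphism $\phi:\PP(1,\ell)\to X$ such that
\[
D(\phi):=\deg\phi^*K_X^{-1}+\age(g^{-1})\leq n,
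\]
where $g$ is the image of the generator of the isotropy group at the orbifold point $\infty$. The space of deformations of $\phi$ with fixed value at $\infty$ has dimension at least $D(\phi)$.
\end{thm}

Let $t=\deg\phi^*L>0$. Over $\C=\PP(1,\ell)\setminus\{\infty\}$, the map $\phi$ lifts to a polynomial map $\gamma:\C\to\CC\setminus\{0\}$, unique up to the $\C^*$-action. As $s\to\infty$, the point $s^{-t}\cdot\gamma(s)$ tends to some $P\neq0$ fixed by $g=e^{2\pi it}$. We have $\age(g^{-1})=n-d(t)-\age(t)$, so~\eqref{e:count} gives
\[
D(\phi)=n+\sum_{s\in\sigma,\ s<t}d(s).
\]
Therefore $t=1/\kappa$ and $D(\phi)=n$.

Let $\MM$ be the affine variety of the polynomial maps $\gamma:\C\to\CC$ such that
\[
f(\gamma(s))=f(P)s^{m/\kappa}+(\text{terms of degree}<m/\kappa),\qquad\forall m\geq0,\ f\in\RR_m.
\]
Note that $f(P)=0$ unless $\kappa$ divides $m$. Every deformation of $\phi$ in Theorem~\ref{t:LZ} lifts to $\MM$, so $\dim\MM\geq n$.

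\begin{lem}\label{l:cover}
The evaluation map $\MM\to\CC$, $\gamma\mapsto\gamma(0)$, is surjective.
\end{lem}

\begin{proof}
Let $f_i\in\RR_{k_i}$ be finitely many generators of $\RR$. The coefficients of $s^j$ in $f_i\circ\gamma$, for $j<k_i/\kappa$, are coordinates on $\MM$. They have positive weights $k_i-j\kappa$ for the $\C^*$-action $(\lambda*\gamma)(s)=\lambda\cdot\gamma(\lambda^{-\kappa}s)$, and the evaluation map is equivariant.

Suppose that $\gamma(0)=0$, and let $t'=\min_i\mathrm{ord}_0(f_i\circ\gamma)/k_i>0$. As $s\to0^+$, the point $s^{-t'}\cdot\gamma(s)$ tends to a point of $\CC\setminus\{0\}$ fixed by $e^{2\pi it'}$. So $t'\geq1/\kappa$, and all the coordinates of $\gamma$ vanish. Thus the fiber over the vertex is a single point, and the evaluation map is finite by the graded Nakayama lemma. Its image is closed, of dimension at least $n$, in the irreducible variety $\CC$.
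\end{proof}

\subsection{Proof of Theorem~\ref{t:sasaki}}
Choose a $\Z_\kappa$-invariant holomorphic slice $S$ to the $\C^*$-orbit of $P$, with coordinates $z_1,\ldots,z_{n-1}$ centered at $P$ and of weights $w_1,\ldots,w_{n-1}$. For $f\in\RR_m$, the power series $f|_S$ only involves monomials $z^a$ with $w\cdot a\equiv m$ mod $\kappa$. Let $\pi_m(f)$ be the sum of its terms with $w\cdot a\leq m$.

We claim that $\pi_m$ is injective. For $\gamma\in\MM$, the curve $v\mapsto v\cdot\gamma(v^{-\kappa})$ extends holomorphically to $v=0$ with value $P$, and is $\Z_\kappa$-equivariant. Near $v=0$, write it as $\lambda(v)\cdot z(v)$, with $\lambda(0)=1$ and $z(v)\in S$. Equivariance and $1\leq w_i\leq\kappa$ give $z_i(v)=O(v^{w_i})$. If $\pi_m(f)=0$, then
\[
v^mf(\gamma(v^{-\kappa}))=\lambda(v)^mf(z(v))=O(v^{m+1}).
\]
So the polynomial $f\circ\gamma$ tends to zero at infinity, and vanishes. By Lemma~\ref{l:cover}, $f=0$.

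By Lemma~\ref{l:hilbert}, the number of monomials with $w\cdot a\leq m$ and $w\cdot a\equiv m$ mod $\kappa$ is $\dim\RR_m$. So $\pi_m$ is a bijection onto their span. Choose $g_i\in\RR_{w_i}$ with $\pi_{w_i}(g_i)=z_i$ for $i<n$, and $\pi_\kappa(g_n)=1$. The monomials of degree $m$ in $g_1,\ldots,g_n$ have distinct lowest weight terms on $S$, so they are linearly independent. By Lemma~\ref{l:hilbert}, they form a basis of $\RR_m$. Hence $\RR=\C[g_1,\ldots,g_n]$ is a polynomial ring, and $\CC\cong\C^n$ with weights $w_1,\ldots,w_n$.

Dividing by the positive reals, we get an equivariant diffeomorphism $Y\cong E_{w_1,\ldots,w_n}$ that is biholomorphic on the quotients. Both $\diff\alpha$ and $\diff\lambda_0$ are then K\"ahler forms on $X$. The convex combinations of $\alpha$ and $\lambda_0$ are thus contact forms with the same Reeb vector field, and Moser's argument concludes.\qed

\section{Zoll convex contact spheres}\label{s:zoll}

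Let $Y=H^{-1}(1)\subset\R^{2n}$ be a Zoll convex contact sphere, $\phi^t$ the Hamiltonian flow of $H$, and $X=Y/S^1$. The Chern classes of $X$ are those of the equivariant bundle $T=\mathrm{T}\R^{2n}|_Y\cong\xi\oplus\C_0$. We will read them off the torsion in the equivariant cohomology of high iterates. The use of this torsion goes back to Radeschi and Wilking \cite{RW}, and the products in~\eqref{e:congruence} below are akin to the $p$-adic Gamma classes of \cite{BPS}.

\subsection{The Clarke action functional}
We need the following facts from \cite[Sections~2 and~3, Lemma~4.1]{MR}. The Clarke functional $\Psi:\Lambda\to(0,\infty)$ is an invariant Morse--Bott function on a contractible $S^1$-space. Its critical values are the positive integers $j$, and the critical manifold $K_j$ is $Y$ with the action $\psi^{jt}$. The Morse index at $y\in K_j$ is $\sum_{0<t<j}\dim\ker(\diff\phi^t(y)-I)$. For $\Lambda_j=\{\Psi<j+\frac12\}$, the module $H^*_{S^1}(\Lambda_j,\Lambda_{j-1};\Z)$ is given by the Thom isomorphism of the negative bundle of $K_j$. Since $K_1$ is the minimum,
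\begin{equation}\label{e:noconj}
\diff\phi^t(y)-I\text{ is invertible for }0<t<1,
\end{equation}
and so $K_j$ has index $2n(j-1)$.

Fix $j=3^r$, and let $\mathcal{U}$ be the set of integers $0<l<j$ prime to $3$. The group $\Z_3\subset S^1$ fixes $K_j$ pointwise. Let $\mathcal{V}$ be the part of the negative bundle of $K_j$ on which $\Z_3$ acts non-trivially.

\begin{lem}\label{l:euler}
In $H^*_{S^1}(K_j;\Z)=\Z[u]/((ju)^n)$, the Euler class of $\mathcal{V}$ is $\pm\prod_{l\in\mathcal{U}}(lu)^n$.
\end{lem}

\begin{proof}
The cohomology of each $K_l$ is given by~\eqref{e:ring} and~\eqref{e:nu}, and lies in even degrees. So the restriction $\Z[u]=H^*_{S^1}(\Lambda)\to H^*_{S^1}(\Lambda_l)$ is surjective, and its kernels $I_l$ satisfy $I_{l-1}/I_l\cong H^*_{S^1}(\Lambda_l,\Lambda_{l-1})$. By induction, $I_l$ is generated by $\prod_{k\leq l}(ku)^n$, and the Thom class at level $j$ is represented by $\pm\prod_{l<j}(lu)^n$.

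The fixed set $\Lambda^{\Z_3}$ consists of the third iterates. It is a copy of $\Lambda$ on which $\Psi$ is multiplied by $3$, and its critical manifolds are the $K_l$ with $3|l$. By the same argument, its Thom class at level $j$ is represented by $\pm\prod_{l<j,\,3|l}(lu)^n$. The first Thom class restricts to the second one multiplied by the Euler class of $\mathcal{V}$, and the lemma follows.
\end{proof}

\subsection{The negative bundles}
Let $J$ be the standard complex structure of $\R^{2n}$, and $A(t)=\nabla^2H(\phi^t(y))$. The index form at $y\in K_j$ is
\[
\int_0^j\langle\eta+A^{-1}J\dot\eta,J\dot\eta\rangle\,\diff t
\]
on $j$-periodic curves $\eta$ modulo constants \cite[Section~2.3]{MR}. It is diagonalized by the operator $D=-A^{-1}J\frac{\diff}{\diff t}$, which is self-adjoint for $\|\eta\|^2=\int\langle A\eta,\eta\rangle$. On an eigenvector with eigenvalue $\theta$, the form equals $(\theta^2-\theta)\|\eta\|^2$. So the negative bundle is isomorphic to the sum of the eigenspaces with $0<\theta<1$.

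Following Bott, we complexify and write $\eta=e^{2\pi ixt}\eta_0$, with $\eta_0$ of period $1$. This turns $D$ into
\[
D_x=D_0+2\pi x\,A^{-1}(-iJ),
\]
acting on $1$-periodic curves in $\C^{2n}$. Let $\NN_x$ be the sum of the eigenspaces of $D_x$ with eigenvalue in $(0,1)$. Since $K_1$ has index zero, $\NN_0=0$. For $x\notin\Z$, neither $0$ nor $1$ is an eigenvalue, because all the solutions of $\dot\eta=0$ and of $\dot\eta=JA\eta$ are $1$-periodic. So the $\NN_x$ with $0<x<1$ are isomorphic to one equivariant vector bundle $\NN$ over $Y$. Over $K_j$, the summands with $x=l/j$ give
\begin{equation}\label{e:bott}
\mathcal{V}\otimes\C\cong\bigoplus_{l\in\mathcal{U}}\NN\otimes\C_l.
\end{equation}

\begin{lem}\label{l:N}
Over $Y$, we have $\NN\cong\C_0^n\oplus\overline T$ and $\NN\otimes\C_1\cong\C_0^n\oplus T$.
\end{lem}

\begin{proof}
The only eigenvalues of $D_0$ in $[0,1]$ are $0$ and $1$. Their eigenbundles are the bundle $\C_0^{2n}$ of constants and the bundle $T\otimes\C$ of solutions of the linearized flow. For small $x$, they split to first order according to the Hermitian form $2\pi x\int\langle-iJ\eta_0,\eta_0\rangle$. On both eigenbundles the integrand is constant in $t$, and the form has signature $(n,n)$. The constants therefore contribute $\C^n_0$ to $\NN_x$ for either sign of $x$. The bundle $T\otimes\C$ contributes a maximal negative subbundle, which is isomorphic to $\overline T$ if $x>0$, and to $T$ if $x<0$. Finally, multiplication by $e^{2\pi it}$ gives $\NN_{x+1}\otimes\C_1\cong\NN_x$.
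\end{proof}

\begin{prop}\label{p:chern}
The total Chern class of $X$ is $(1+u)^n\in\Z[u]/(u^n)$.
\end{prop}

\begin{proof}
Write $c_a(T)=b_au^a$ for $a<n$. We have $b_{n-1}=\chi(X)=n$. Suppose that $b_a\neq\binom na$ for some $a\leq n-2$, and take $a$ minimal. Then $\delta(u)=\ch(T)-ne^u$ has lowest term of degree $a$. Lemma~\ref{l:N} gives $\delta(u)=e^u\delta(-u)$, so $a$ is even and $a\geq2$.

Let $F(v)=\sum_{k<n}(-1)^kb_kv^k$. Over $K_j$ the class $u$ of $Y$ becomes $ju$, so the top Chern class of $\NN\otimes\C_l$ is $(lu)^{2n}F(j/l)$ for $l\in\mathcal{U}$. By~\eqref{e:bott} and Lemma~\ref{l:euler}, $\prod_{l\in\mathcal{U}}F(j/l)\equiv\pm1$ mod $j^n$, and reduction mod $3$ shows that the sign is $+$. The involution $l\mapsto j-l$ gives $\prod_{l\in\mathcal{U}}(1-j/l)=1$. Hence, in the $3$-adic integers,
\begin{equation}\label{e:congruence}
\prod_{l\in\mathcal{U}}G(j/l)\equiv1\mod j^n,\qquad G(v):=\frac{F(v)}{(1-v)^n}=1+\beta v^a+\beta'v^{a+1}+\ldots,
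\end{equation}
where $G$ has integer coefficients, is independent of $j$, and $\beta\neq0$. Let $s_k=\sum_{l\in\mathcal{U}}l^{-k}$. Since $a+2\leq\min\{n,2a\}$, we get
\[
\beta s_a+\beta'js_{a+1}\equiv0\mod j^2.
\]
As $a+1$ is odd, $s_{a+1}\equiv0$ mod $j$. Next, $s_a\equiv\Sigma_r:=\sum_{l\in\mathcal{U}}l^a$ mod $3^r$. We have $\Sigma_1\equiv2$ mod $3$, and the binomial formula gives $\Sigma_{r+1}\equiv3\Sigma_r$ mod $3^{r+1}$. So $s_a$ has $3$-adic valuation $r-1$. Thus $3^{r+1}$ divides $\beta$ for every $r$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{t:zoll}}
By Theorems~\ref{t:five} and~\ref{t:strata}(iii), we can assume $n\geq4$. The rest is a surgery argument of the kind used for great circle fibrations \cite{Sat}.

The classifying map of $Y\to X$ gives a homotopy equivalence $h:X\to\CP^{n-1}$. By Sullivan's classification (see \cite[Section~14C]{Wal} and \cite{MM}), $h$ is homotopic to a homeomorphism if and only if its splitting invariants along $\CP^k$ vanish for $1\leq k\leq n-2$. For even $k$, the invariant is $(\operatorname{sign}(h^{-1}\CP^k)-1)/8$. It vanishes by the signature theorem, since $h$ preserves the Pontryagin classes by Proposition~\ref{p:chern}. For odd $k$, it is a Kervaire invariant. By Sullivan's formula, these invariants vanish if the normal invariant $\eta:\CP^{n-1}\to G/\mathrm{Top}$ pulls back to zero the Kervaire classes in $H^{4*+2}(G/\mathrm{Top};\F_2)$.

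By~\eqref{e:noconj}, the homogeneous map $z\mapsto z-\phi^{1/2}(z)$ is a local diffeomorphism of $\R^{2n}\setminus\{0\}$. It induces a covering map, hence a diffeomorphism, $Y\to S^{2n-1}$, which conjugates $\psi^{1/2}$ to the antipodal map. So $Y/\Z_2\cong\RP^{2n-1}$. The pullback of $h$ along the circle bundle $\pi:\RP^{2n-1}\to\CP^{n-1}$ is a homotopy equivalence $Y/\Z_2\to\RP^{2n-1}$ with normal invariant $\eta\circ\pi$. Every self homotopy equivalence of $\RP^{2n-1}$ is homotopic to a linear map, so $\eta\circ\pi$ is null-homotopic. Since $\pi^*$ is injective in $\F_2$ cohomology, $\eta$ pulls back the Kervaire classes to zero.

Thus $h$ is homotopic to a homeomorphism. The latter preserves the Euler classes of the circle bundles, and so lifts to an equivariant homeomorphism $Y\to S^{2n-1}$.\qed

\appendix

\section{Two arithmetic lemmas}\label{a:arith}

The first lemma is a classical consequence of Dirichlet's theorem $L(1,\chi)\neq0$. It underlies both Franz's independence lemma and the terminal lemma of \cite{MoS}.

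\begin{lem}\label{l:dirichlet}
Let $g:\Z\to\C$ be $k$-periodic. If $\sum_{l\geq1}g(lj)/l$ converges to zero for every $j\geq1$, then $g=0$.
\end{lem}

\begin{proof}
We use induction on $k$, the case $k=1$ being clear. For a prime $p|k$, the function $l\mapsto g(pl)$ is $k/p$-periodic and satisfies the hypothesis, so it vanishes. Hence $g$ is supported on the units mod $k$, and $g=\sum_\chi a_\chi\chi$ is a combination of Dirichlet characters. Convergence excludes the principal character. The hypothesis reads $\sum_\chi a_\chi L(1,\chi)\chi(j)=0$ for all $j$, so every $a_\chi$ vanishes.
\end{proof}

\begin{lem}\label{l:coprime}
Let $d\in\{2,3\}$, let $p_1>\ldots>p_r\geq2$ be pairwise coprime, and define $S_i$ as in Section~\ref{s:isolated}. Assume that there are multisets $T_i$ of $d-1$ units of $\Z/p_i$ satisfying~\eqref{e:reduction}, and also~\eqref{e:product} if $d=3$. Then $r\leq d$.
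\end{lem}

\begin{proof}
Suppose that $r>d$. If $p_i>2$, no element of $S_i$ is its own opposite. Since $S_i$ has $2r-d-1$ elements, it contains $r-d$ disjoint pairs of opposite residues. The residue $1$ does not occur in $S_1$. So there are $r-d$ disjoint pairs among $p_2,\ldots,p_r$ with sum $p_1$, and $r\leq2d-1$.

If $(d,r)=(2,3)$, then $p_1=p_2+p_3$, and $S_2=\{p_3,p_3,-1\}$ has no opposite pair. If $(d,r)=(3,5)$, then $p_1=p_2+p_5=p_3+p_4$ and $S_2=\{p_5,p_3,p_4,p_5,-1,-1\}$. Two disjoint opposite pairs in $S_2$ would force $p_3=p_4$.

There remains $(d,r)=(3,4)$. We claim:
\begin{itemize}
\item[$(*)$] If $p_i>2$, then among the residues mod $p_i$ of the other three numbers, either one equals $1$, or two are opposite and have square $1$.
\end{itemize}
Indeed, if none equals $1$, they are of the form $x,-x,y$. Then $T_i=\{y,-1\}$, and~\eqref{e:product} gives $x^2=1$. We now apply $(*)$ repeatedly.

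Suppose that $p_1=p_2+p_l$ with $l\in\{3,4\}$. The residues mod $p_2$ are $p_l,p_3,p_4$, so $p_2=p_3+p_4$. If $l=3$, the residues mod $p_3$ all equal $p_4$, against $(*)$. If $l=4$, they are $2p_4,p_4,p_4$, which forces $p_3=2p_4-1$. The residues mod $p_4$ then all equal $-1$, so $p_4=2$. This gives the quadruple $(7,5,3,2)$.

Suppose that $p_1=p_3+p_4$. One of these three numbers is even, so $p_2$ is odd. The residues mod $p_2$ are $p_1-p_2,p_3,p_4$, which leaves three cases.
\begin{itemize}
\item $p_1=p_2+1$. Then $p_4$ is odd, and the residues mod $p_3$ are $p_4,p_4-1,p_4$, so $p_3=2p_4-1$. The residues mod $p_4$ are $-1,-2,-1$, so $p_4=3$. This gives $(8,7,5,3)$.
\item $p_1+p_3=2p_2$. Then $p_4=2e$ and $p_2=p_3+e$, with $e$ even. The residues mod $p_3$ are $2e,e,2e$, and $p_3>4$, against $(*)$.
\item $p_1+p_4=2p_2$. Then $p_3=2e$ and $p_2=p_4+e$, with $e<p_4<2e$. The residues mod $p_3$ are $p_4,p_4-e,p_4$. So $p_4=e+1$ or $2p_4=3e$, and by coprimality the latter means $e=2$ and again $p_4=e+1$. The residues mod $p_4$ are $-2,-1,-2$, so $p_4=3$. This gives $(7,5,4,3)$.
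\end{itemize}
Finally, $(7,5,3,2)$ and $(7,5,4,3)$ violate $(*)$ mod $7$, and $(8,7,5,3)$ violates it mod $5$.
\end{proof}

\end{document}
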